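\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\G}{\mathbb G}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathbf W}
\newcommand{\Pot}{\mathbf P}
\newcommand{\So}{S^{1,p}_0}
\newcommand{\Lap}{\Delta_{\G,\,p}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lane--Emden equations with general measure data]
{Comparison and solvability for quasilinear Lane--Emden equations with general measure data on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

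\begin{abstract}
We study the equation $-\Lap u=u^q+\lambda\om$, $q>p-1>0$, in an arbitrary bounded open subset of a Carnot group, for a finite measure $\om\ge0$ whose support may reach the boundary. We replace the compact support hypothesis in the solvability criterion of Phuc and Verbitsky by a Hardy inequality near the boundary, which is necessary up to a logarithmic factor. We also show that the admissible $\lambda$ form a closed interval, throughout which there is a minimal solution. The main tool is a comparison principle for all nonnegative finite measures, including those singular with respect to capacity. It gives the uniqueness of potential theoretic solutions of $-\Lap u=\mu$ and, in $\mathbb R^n$, the uniqueness of renormalized solutions of the $p$-Laplace equation with nonnegative measure data.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the existence and minimality of solutions to the Lane--Emden type problem
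\begin{equation}\label{LE}
\left\{\begin{array}{rcll}
-\Lap u&=&u^q+\lambda\om&\text{in }\Om,\\
u&=&0&\text{on }\partial\Om.
\end{array}\right.
\end{equation}
Here $\G$ is a Carnot group of any step, with homogeneous dimension $M$ and horizontal gradient $X=(X_1,\dots,X_m)$, and
$$\Lap u=\sum_{i=1}^mX_i(|Xu|^{p-2}X_iu).$$
The set $\Om\subset\G$ is bounded and open, with no regularity assumed, $q>p-1>0$, $\lambda\ge0$, and $\om$ is a finite measure on $\Om$. All measures in this paper are nonnegative, and $\om_E$ is the restriction of $\om$ to $E$. We put
$$r=\frac q{p-1},\qquad r'=\frac q{q-p+1},\qquad R={\rm diam}(\Om),\qquad T_ku=\min\{u,k\}.$$

For the Laplacian, solvability is understood up to the boundary through the work of Baras and Pierre \cite{BP}, Brezis and Cabr\'e \cite{BC}, and Kalton and Verbitsky \cite{KaV}, all of which uses linearity. For $p\ne2$, Bidaut-V\'eron \cite{BV} obtained necessary conditions and a priori estimates. Phuc and Verbitsky then characterized the admissible compactly supported measures, first in $\mathbb R^n$ \cite{PV1}, \cite{PV2} and later on Carnot groups \cite{PV3}. Related results for exponential sources and for systems are in \cite{NV}, \cite{BNV}, \cite{MW}.

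The criterion of \cite{PV3} involves the Wolff potentials
$$\W^t\mu(x)=\int_0^t\Big[\frac{\mu(B_\tau(x))}{\tau^{M-p}}\Big]^{\frac1{p-1}}\frac{d\tau}\tau,\qquad \W=\W^{2R},$$
and the capacity
$$C_{p,r'}(E)=\inf\{\|f\|^{r'}_{L^{r'}(\G)}:\ f\ge0,\ \mathbf G_p(f)\ge1\text{ on }E\},$$
where $\mathbf G_p$ is the Bessel potential of order $p$ associated with the sub-Laplacian. The Riesz measure $-\Lap u$ of a $p$-superharmonic function $u$ is denoted by $\mu[u]$.

\begin{definition}[\cite{PV3}]\label{def}
Let $\mu$ be a finite measure on $\Om$. A {\it potential theoretic solution} with datum $\mu$ is a $p$-superharmonic function $u\ge0$ in $\Om$ such that $\mu[u]=\mu$, $T_ku\in\So(\Om)$ for all $k>0$, and $u\le A\,\W\mu$ in $\Om$ for some constant $A$.
\end{definition}

In \cite{PV3} the constant $A$ is a fixed universal one; by Theorem \ref{comp} below this makes no difference. A potential theoretic solution of \eqref{LE} is a function $u\in L^q(\Om)$ which is a potential theoretic solution with datum $u^q+\lambda\om$. The main theorem of \cite{PV3}, with two equivalent conditions omitted, reads as follows.

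\begin{theorem}[{\cite[Theorem 1.2]{PV3}}]\label{PV}
Suppose that ${\rm supp}(\om)\Subset\Om$ and that \eqref{LE} with $\lambda=1$ has a nonnegative $p$-superharmonic distributional solution in $L^q(\Om)$. Then, for some $C$,
\begin{gather}
\om(E)\le C\,C_{p,r'}(E)\quad\text{for all compact }E\subset\Om,\label{cap}\\
\int_B(\W\om_B)^q\,dx\le C\,\om(B)\quad\text{for all balls }B,\label{ball}\\
\W[(\W\om)^q]\le C\,\W\om\quad\text{in }\Om.\label{iter}
\end{gather}
Conversely, if a finite measure $\om$ satisfies one of these conditions with $C\le C_0(M,p,q)$, then \eqref{LE} with $\lambda=1$ has a potential theoretic solution.
\end{theorem}

This leaves three questions. Condition \eqref{cap} is not necessary when $\om$ reaches the boundary (Remark \ref{ex1}), so a different criterion is needed there. The constants in the two halves do not match, so the range of admissible $\lambda$ is not described. Finally, no distinguished solution is singled out, since uniqueness was unknown even without the term $u^q$.

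That uniqueness question is a well-known problem in $\mathbb R^n$; see \cite{DMOP}, \cite{Kil}, \cite{PV4}. The answer is known to be positive for measures which do not charge sets of zero $p$-capacity \cite{BGO}, for $p=2$ \cite{St} and $p=n$ \cite{GIS}, for pairs of solutions assumed in advance to be close \cite{DMOP}, \cite{Gu}, and for a point mass \cite{KiV}. On Carnot groups, the uniqueness of the fundamental solution for $1<p<M$ was proved only very recently by Garofalo \cite{Ga}. Our first theorem settles the problem for every nonnegative finite measure.

\begin{theorem}\label{comp}
Let $1<p<\infty$. Every finite measure $\mu$ on $\Om$ is the datum of exactly one potential theoretic solution $\Pot\mu=\Pot_\Om\mu$. Moreover,
$$\Pot\mu\le z\quad\text{in }\Om$$
for every $p$-superharmonic function $z\ge0$ in $\Om$ with $\mu[z]\ge\mu$.
\end{theorem}

In $\mathbb R^n$, a renormalized solution in the sense of \cite{DMOP} with nonnegative datum has a $p$-superharmonic representative, which satisfies $u\le A\,\W\mu$ by \cite[Theorem 2.1]{PV1}. It is therefore a potential theoretic solution, and we obtain the following.

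\begin{corollary}
If $\Om\subset\mathbb R^n$ is bounded and open and $\mu\ge0$ is a finite measure on $\Om$, then the renormalized solution of $-\Delta_pu=\mu$ in $\Om$, $u=0$ on $\partial\Om$, is unique.
\end{corollary}

We now return to \eqref{LE}. By an {\it upper solution} we mean a $p$-superharmonic function $z\ge0$ in $\Om$ with $\mu[z]\ge z^q+\lambda\om$; no boundary condition or global integrability is imposed. With $v=\Pot\om$, consider the following conditions.
\begin{itemize}
\item[(C)] For each compact $K\subset\Om$ there is $C_K$ such that $\om(E)\le C_K\,C_{p,r'}(E)$ for all compact $E\subset K$.
\item[(H$_N$)] There are a compact set $K\subset\Om$ and a constant $C$ such that
$$\int_\Om v^{q-p+1}\log^N(e+v)\,|\varphi|^p\,dx\le C\int_\Om|X\varphi|^p\,dx,\quad\varphi\in C_0^\infty(\Om\setminus K).$$
\end{itemize}
Our main result on \eqref{LE} makes no assumption on the support of $\om$.

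\begin{theorem}\label{main}
Let $q>p-1>0$, let $\om\ne0$ be a finite measure on $\Om$, and let $v=\Pot\om$. There is $\lambda^*\in[0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] An upper solution exists if and only if $\lambda\le\lambda^*$. For each such $\lambda$ there is a least upper solution $u_\lambda$, and $\mu[u_\lambda]=u_\lambda^q+\lambda\om$.
\item[(ii)] If $0<\lambda<\lambda^*$, then $u_\lambda$ is a potential theoretic solution of \eqref{LE}, and
\begin{equation}\label{mass}
\int_\Om u_\lambda^q\,dx+\lambda\om(\Om)\le\big[1-(\lambda/\lambda^*)^{r-1}\big]^{-r'}\lambda\om(\Om).
\end{equation}
\item[(iii)] If $\lambda^*>0$, then {\rm(C)} and {\rm(H$_0$)} hold. In fact, for all $\varphi\in C_0^\infty(\Om)$ and all Borel sets $E\subset\Om$,
\begin{gather}
\int_\Om v^{q-p+1}|\varphi|^p\,dx\le(\lambda^*)^{1-r}\int_\Om|X\varphi|^p\,dx,\label{hardy}\\
\int_\Om(\Pot\om_E)^q\,dx\le r'(\lambda^*)^{1-r}\,\om(E).\label{testing}
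\end{gather}
\item[(iv)] Conversely, if {\rm(C)} holds and {\rm(H$_N$)} holds for some $N>2\max\{p,2\}-1$, then $\lambda^*>0$, and for all small $\lambda$,
$$\lambda^{\frac1{p-1}}v\le u_\lambda\le C\lambda^{\frac1{p-1}}(1+v).$$
\end{itemize}
\end{theorem}

If ${\rm supp}(\om)\Subset\Om$, then $v$ is bounded near $\partial\Om$, so (H$_N$) is automatic and (iii)--(iv) reduce to the criterion \eqref{cap}. In general a logarithmic gap remains between (iii) and (iv). The logarithm cannot be deleted (Remark \ref{ex2}), but we do not know the best $N$. We also do not claim that (iv) covers every non-compactly supported measure satisfying \eqref{cap}; for those, $\lambda^*>0$ by Theorem \ref{PV}, and (i)--(iii) apply.

Minimal solutions exist on the whole group as well. For $\G=\mathbb R^n$, part (i) of the next theorem answers, for the $p$-Laplacian, a question raised in \cite[Sect. 3]{PV4}.

\begin{theorem}\label{global}
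Let $1<p<M$, $q>p-1$, and let $\om$ be a locally finite measure on $\G$.
\begin{itemize}
\item[(i)] If $\W^\infty\om<\infty$ a.e., there is a least $p$-superharmonic $u\ge0$ on $\G$ with $\mu[u]\ge\om$. It satisfies $\mu[u]=\om$ and $\inf_\G u=0$.
\item[(ii)] If $\mu[u]\ge u^q+\om$ has a nonnegative $p$-superharmonic solution on $\G$, then it has a least one, which satisfies $\mu[u]=u^q+\om$ and $\inf_\G u=0$.
\end{itemize}
\end{theorem}

Several ingredients of the proofs are borrowed. Testing two equations with functions of the quotient of their solutions goes back to D\'iaz and Sa\'a \cite{DS}. For a point mass, the finiteness of the resulting energy and the asymptotic proportionality of the two gradients (compare Lemma \ref{flux}) appear in \cite{Ga}, where they are combined with the continuity of solutions away from the pole. The splitting of the Riesz measure in Sect. \ref{sec3} is that of \cite{DMOP}, and the way Wolff potentials are used there comes from \cite{KKT}. The main new step is Lemma \ref{key}. It rests on an identity for three functions, and produces a $p$-superharmonic function which carries only the part of the singular measure where the quotient of two given solutions is large.

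Theorem \ref{comp} is proved in Sect. \ref{sec4}, Theorem \ref{main} in Sect. \ref{sec5}, and Theorem \ref{global} in Sect. \ref{sec6}.

\section{Preliminaries on Carnot groups}

The Lie algebra of the connected, simply connected group $\G$ is stratified as $\mathfrak g_1\oplus\dots\oplus\mathfrak g_\ell$. The fields $X_1,\dots,X_m$ form a basis of $\mathfrak g_1$, and $M=\sum_i i\dim\mathfrak g_i$. Balls refer to the Carnot--Carath\'eodory distance $d$, and their Haar measure is $|B_t(x)|=ct^M$.

The space $S^{1,p}(\Om)$ consists of the $u\in L^p(\Om)$ with $Xu\in L^p(\Om)$, and $\So(\Om)$ is the closure of $C_0^\infty(\Om)$ in it. The usual product, chain and truncation rules hold. The embedding $\So(\Om)\subset L^p(\Om)$ is compact, and for some $\kappa>1$,
\begin{equation}\label{sob}
\|\varphi\|_{L^p}\le CR\,\|X\varphi\|_{L^p},\qquad\|\varphi\|_{L^{p\kappa}}\le C(R)\|X\varphi\|_{L^p},\qquad\varphi\in\So(\Om).
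\end{equation}
One can take $\kappa=M/(M-p)$ if $p<M$; see \cite{HK}, \cite{BB}. Sobolev functions are taken quasicontinuous with respect to the $S^{1,p}$-capacity, and a measure is {\it diffuse} if it vanishes on sets of capacity zero. Convergence of measures is {\it vague} when tested on compactly supported continuous functions, and {\it narrow} when tested on bounded continuous functions. Unless indicated otherwise, integrals are over $\Om$ with respect to Haar measure.

For $\alpha,\beta\in\mathbb R^m$ put
$$\A(\alpha)=|\alpha|^{p-2}\alpha,\qquad D(\alpha,\beta)=(\A(\alpha)-\A(\beta))\cdot(\alpha-\beta).$$
With $\phi(t)=(|\alpha|+t)^{p-2}t$, one has the standard equivalences
\begin{equation}\label{equiv}
|\A(\alpha)-\A(\beta)|\approx\phi(|\alpha-\beta|),\qquad D(\alpha,\beta)\approx|\alpha-\beta|\,\phi(|\alpha-\beta|),
\end{equation}
with constants depending only on $p$. We need three consequences, all of a familiar type (cf. \cite{DE}).

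\begin{lemma}
For each $\ep>0$ there is $C_\ep$ such that, for all $\alpha,\beta,\gamma\in\mathbb R^m$,
\begin{gather}
|\alpha-\beta|^p\le\ep|\alpha|^p+C_\ep D(\alpha,\beta),\label{e1}\\
|\A(\alpha)-\A(\beta)|^{p'}\le\ep|\alpha|^p+C_\ep|\alpha-\beta|^p,\label{e2}\\
D(\beta,\gamma)\le(1+\ep)D(\alpha,\gamma)+C_\ep D(\alpha,\beta).\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Let $x=|\alpha-\beta|$, $y=|\alpha-\gamma|$, and let $\delta>0$ be small. The first two inequalities follow from \eqref{equiv} by separating the cases $x\le\delta|\alpha|$ and $x>\delta|\alpha|$. For the third, expanding the product gives
$$D(\beta,\gamma)\le D(\alpha,\gamma)+D(\alpha,\beta)+C\big(y\phi(x)+x\phi(y)\big).$$
The function $\phi$ increases, $\phi(\delta t)\le\delta^{\min\{1,p-1\}}\phi(t)$, and $\phi(t/\delta)\le C_\delta\phi(t)$. So the last bracket is at most $2\delta^{\min\{1,p-1\}}y\phi(y)$ if $x\le\delta y$, and at most $C_\delta\,x\phi(x)$ otherwise.
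\end{proof}

\section{$p$-superharmonic functions and their Riesz measures}\label{sec3}

For a $p$-superharmonic $u\ge0$ one sets $Xu=\lim_kXT_ku$. Then $\A(Xu)$ is locally integrable, and $\mu[u]$ is defined by
\begin{equation}\label{riesz}
\int\A(Xu)\cdot X\varphi=\int\varphi\,d\mu[u],\qquad\varphi\in C_0^\infty(\Om).
\end{equation}
We use the following standard facts. See \cite{TW}, \cite{BB}, and, in $\mathbb R^n$, \cite{HKM}, \cite{KM1}.
\begin{itemize}
\item[(P1)] A $p$-superharmonic function is quasicontinuous, is finite off a set of capacity zero, and equals its essential lower limit at every point. Thus a.e.\ inequalities between such functions hold everywhere. Its truncations are weak supersolutions in $S^{1,p}_{\rm loc}$, and every weak supersolution has a $p$-superharmonic representative.
\item[(P2)] If nonnegative $p$-superharmonic functions $u_n$ converge a.e.\ to an a.e.\ finite function, the limit has a $p$-superharmonic representative $u$, and $\mu[u_n]\to\mu[u]$ vaguely. For an increasing sequence, $u$ is the pointwise limit.
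\item[(P3)] If $u\in S^{1,p}(\Om)$ is $p$-superharmonic, then $\mu[u]$ is diffuse and \eqref{riesz} holds for all $\varphi\in\So(\Om)$.
\item[(P4)] For $\psi\in\So(\Om)$ there is a unique $w\in\So(\Om)$, $w\ge\psi$, with $\int\A(Xw)\cdot X(f-w)\ge0$ for all $f\in\So(\Om)$, $f\ge\psi$. This solution of the obstacle problem is the least weak supersolution in $\So(\Om)$ lying above $\psi$.
\end{itemize}

\begin{theorem}[\cite{KM2}, \cite{TW}]\label{wolff}
If $u\ge0$ is $p$-superharmonic in $B_{3t}(x)$, then
$$c_1\W^t\mu[u](x)\le u(x)\le C\inf_{B_t(x)}u+C\,\W^{2t}\mu[u](x),$$
with positive constants independent of $u$, $x$ and $t$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1 and its proof]{PV3}}]\label{exist}
For each finite measure $\mu$ on $\Om$ there is a potential theoretic solution $u$ such that
\begin{equation}\label{energy}
u\le A_0\W\mu,\qquad\int|XT_ku|^p\le k\mu(\Om)\quad(k>0),
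\end{equation}
where $A_0$ does not depend on $\mu$ or $\Om$.
\end{theorem}

We shall often use that $\W(\mu+\nu)\le C(\W\mu+\W\nu)$, that $\W\mu\le\W^t\mu+C(t,\mu)$ for finite $\mu$, and hence that $\W\mu$ is bounded on sets at positive distance from ${\rm supp}(\mu)$.

Let $\T$ be the class of $p$-superharmonic $u\ge0$ in $\Om$ with $T_ku\in\So(\Om)$ for all $k$. We write $\bar u=1+u$.

\begin{lemma}\label{struct}
Let $u\in\T$. Then $\mu[u]=\mu_0[u]+\mu_\infty[u]$, where both measures are nonnegative, $\mu_0[u]$ is diffuse, and
\begin{equation}\label{ren}
\int\A(Xu)\cdot X\varphi=\int\varphi\,d\mu_0[u]
\end{equation}
for every $\varphi\in\So(\Om)$ vanishing on $\{u\ge k\}$ for some $k$. The measures $k^{-1}|XT_ku|^pdx$, $k\ge1$, have bounded mass and converge vaguely to $\mu_\infty[u]$. Moreover, $\log\bar u\in\So(\Om)$.
\end{lemma}

\begin{proof}
Let $\mu_k=\mu[T_ku]$. Testing with $(k-u)_+\varphi$, $\varphi\in C_0^\infty(\Om)$, shows that $\mu_l=\mu_k$ on $\{u<k\}$ for $l>k$. Let $\mu_0[u]$ be the increasing limit of the restrictions of $\mu_k$ to $\{u<k\}$. By (P3) it is diffuse and satisfies \eqref{ren}. Since $\mu_l\to\mu[u]$ vaguely, $\mu_0[u]\le\mu[u]$.

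The nonnegative test function $T_1u-T_ku/k$ gives $k^{-1}\int|XT_ku|^p\le\int|XT_1u|^p$ for $k\ge1$. Summing over dyadic levels we get $Xu/\bar u\in L^p(\Om)$, and so $\log\bar u\in\So(\Om)$. Finally, test with $(1-T_ku/k)\varphi$, $\varphi\in C_0^\infty(\Om)$. Dominated convergence and \eqref{riesz} give $k^{-1}\int\varphi|XT_ku|^p\to\int\varphi\,d(\mu[u]-\mu_0[u])$.
\end{proof}

For $u\in\T$ and a measurable set $S\subset\Om$ define
$$\F_u(S)=\limsup_{k\to\infty}\frac1k\int_S|XT_ku|^p.$$

\begin{lemma}\label{small}
Let $u\in\T$, $c\ge0$, and let $\nu$ be a finite measure on $\Om$. Then
$$\F_u(\{u\le c+\W\nu\})\le C\nu(\Om),\qquad C=C(\G,p).$$
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $8R$ centered in $\Om$, and let $z$ be the solution in $B$ with datum $\nu$ given by Theorem \ref{exist}. Then $z\ge c_1\W\nu$ in $\Om$. Put $\zeta=\min\{4z/(c_1k),1\}$. This function equals $1$ where $\W\nu\ge k/4$, tends to $0$ a.e.\ as $k\to\infty$, and satisfies $\int|X\zeta|^p\le Ck^{1-p}\nu(\Om)$. Test \eqref{ren} with $(k-u)_+\zeta^p\,T_1u\ge0$:
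$$\int\zeta^p\,T_1u\,|XT_ku|^p\le pk\int\zeta^{p-1}\,T_1u\,|XT_ku|^{p-1}|X\zeta|+k\int\zeta^p|XT_1u|^p.$$
By Young's inequality and dominated convergence,
$$\frac1k\int\zeta^p\,T_1u\,|XT_ku|^p\le C\nu(\Om)+o(1).$$
Let $S=\{u\le c+\W\nu\}$. For large $k$ we have $\zeta=T_1u=1$ on $S\cap\{u\ge k/2\}$. Hence $\F_u(S)\le\frac12\F_u(S)+C\nu(\Om)$, and $\F_u(S)$ is finite by Lemma \ref{struct}.
\end{proof}

Let $u$ be a potential theoretic solution with datum $\mu$, and let $F\subset O\subset\Om$ with $F$ compact and $O$ open. If $O'$ is open and $F\subset O'\Subset O$, then
\begin{equation}\label{split}
u\le c+A'\,\W\mu_F+A'\,\W\mu_{O\setminus F}\quad\text{in }O'.
\end{equation}
Here $c$ depends on the sets, but $A'$ depends only on $A$ and $p$.

\begin{lemma}\label{tight}
If $u$ is a potential theoretic solution, then $\mu_\infty[u]$ is concentrated on $\{u=\infty\}$, and $\inf_K\F_u(\Om\setminus K)=0$, the infimum being over compact $K\subset\Om$.
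\end{lemma}

\begin{proof}
Let $\mu=\mu[u]$ and let $F\subset\{u\le j\}$ be compact. By Theorem \ref{wolff}, $\W^{4R}\mu$ is bounded on $F$. If $y$ is a point of $F$ nearest to $x$, then $\mu_F(B_t(x))\le\mu(B_{2t}(y))$ for all $t$, so $\W\mu_F$ is bounded in $\Om$. By \eqref{split} and the two preceding lemmas,
$$\mu_\infty[u](F)\le\F_u(O')\le C\mu(O\setminus F).$$
Shrinking $O$ to $F$ gives $\mu_\infty[u](F)=0$, which proves the first claim.

Next let $K_0\subset\Om$ be compact and let $K\subset\Om$ be a compact neighborhood of $K_0$. Off $K$ we have $u\le c+A'\W\mu_{\Om\setminus K_0}$. Thus $\F_u(\Om\setminus K)\le C\mu(\Om\setminus K_0)$, which can be made arbitrarily small.
\end{proof}

\section{Uniqueness and the comparison principle}\label{sec4}

In the first three lemmas of this section, $u$ and $v$ are any two potential theoretic solutions in $\Om$. We use the notation
\begin{gather*}
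\rho=\log(\bar u/\bar v),\qquad\alpha=X\log\bar u,\qquad\beta=X\log\bar v,\qquad s=u+v,\\
\eta_k=\frac{T_ks}k,\qquad d\pi_k=\frac1k|XT_ks|^p\,dx,\qquad\theta_f=\frac{\bar f}{\bar u+\bar v},
\end{gather*}
where $k\ge1$ and $f\in\T$, $f\le s$. Then $\rho,\eta_k\in\So(\Om)$, and $\eta_k\downarrow0$ off a set of capacity zero. By Lemmas \ref{struct} and \ref{tight} and H\"older's inequality,
\begin{gather}
\sup_k\pi_k(\Om)<\infty,\qquad\inf_K\limsup_{k\to\infty}\pi_k(\Om\setminus K)=0,\label{pitight}\\
\int_S|Xf|^{p-1}|X\eta_k|\le C(f)\,\pi_k(S)^{1/p}\qquad(S\subset\Om).\label{holder}
\end{gather}

\begin{lemma}
{\rm(a)} Let $f,g\in\T$ with $f,g\le s$, and let $\rho_{fg}=\log(\bar f/\bar g)$. For a bounded open interval $I$ put
$$H=\int_0^{\rho_{fg}}\chi_I(t)\,dt,\qquad\widetilde H=\int_0^{\rho_{fg}}e^{(p-1)t}\chi_I(t)\,dt.$$
Then
\begin{multline}\label{DS}
\int_{\{\rho_{fg}\in I\}}(1-\eta_k)\bar f^{\,p-1}D(X\log\bar f,X\log\bar g)\\
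=\int(1-\eta_k)\big(H\,d\mu_0[f]-\widetilde H\,d\mu_0[g]\big)
+\int\big(H\A(Xf)-\widetilde H\A(Xg)\big)\cdot X\eta_k.
\end{multline}

{\rm(b)} For every bounded $\Psi\in\So(\Om)$,
\begin{equation}\label{logeq}
\int\A(\alpha)\cdot X\Psi-(p-1)\int|\alpha|^p\Psi=\int\Psi\,\bar u^{1-p}\,d\mu_0[u].
\end{equation}
The same holds with $v,\beta$ in place of $u,\alpha$.
\end{lemma}

\begin{proof}
For (a), test \eqref{ren} for $f$ with $(1-\eta_k)H$ and for $g$ with $(1-\eta_k)\widetilde H$. Subtract, using $\bar g^{p-1}e^{(p-1)\rho_{fg}}=\bar f^{p-1}$. For (b), test with $\Psi\,(\bar u^{1-p}-l^{1-p})_+$ and let $l\to\infty$. Dominated convergence applies because $\alpha\in L^p(\Om)$ and $\mu_0[u]$ is finite.
\end{proof}

The next lemma shows that at high levels all the gradients involved become parallel to $Xs$.

\begin{lemma}\label{flux}
Let $w\in\T$, $w\le u$, and $\gamma=X\log\bar w$.
\begin{itemize}
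\item[(a)] $\bar u^{p-1}D(\alpha,\beta)$ is integrable over $\{|\rho|<b\}$ for every $b>0$.
\item[(b)] If $w$ is bounded, then $\int\bar w^{p-1}D(\alpha,\gamma)\le C$, with $C$ independent of $w$.
\item[(c)] For $f\in\{u,v,w\}$, as $k\to\infty$,
$$\frac1k\int_{\{s<k\}}|Xf-\theta_fXs|^p\to0,\qquad\int|\A(Xf)-\theta_f^{p-1}\A(Xs)|\,|X\eta_k|\to0.$$
\item[(d)] For $f\in\{u,v,w\}$, we have $\int\varphi\,\theta_f^{p-1}d\pi_k\to\int\varphi\,d\mu_\infty[f]$ if $\varphi\in C_0^\infty(\Om)$ or $\varphi\equiv1$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $I=(-b,b)$ in \eqref{DS}. For $(f,g)=(u,v)$ the right side is bounded in $k$ by \eqref{holder}, and (a) follows. For $(f,g)=(w,u)$ we have $-b\le H\le0$ and $|\widetilde H|\le1/(p-1)$, so the right side is at most
$$\frac1{p-1}\Big(\mu[u](\Om)+\int|Xu|^{p-1}|X\eta_k|\Big)+b\int|Xw|^{p-1}|X\eta_k|.$$
This is bounded in $k$, so the analogue of (a) holds for the pair $(w,u)$. If $w$ is bounded, then $Xw\in L^p(\Om)$, and the last term tends to $0$ because $\|X\eta_k\|_{L^p}^p=k^{1-p}\pi_k(\Om)$. Letting $k\to\infty$ and then $b\to\infty$ proves (b).

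We claim that for both pairs $(f,g)$,
\begin{equation}\label{prop}
\frac1k\int_{\{s<k\}}\min\{\bar f,\bar g\}^p\,|X\rho_{fg}|^p\to0.
\end{equation}
By \eqref{e1}, the part over $\{|\rho_{fg}|<b\}$ is at most
$$C\ep+C_\ep\int_{\{|\rho_{fg}|<b,\ s<k\}}\frac{\bar f}k\ \bar f^{\,p-1}D(X\log\bar f,X\log\bar g),$$
and this integral tends to $0$ by dominated convergence. Where $\rho_{fg}\le-b$ and $s<k$, we have $f<e^{-b}(1+k)$ and $\bar f|X\rho_{fg}|\le|Xf|+e^{-b}|Xg|$. By Lemma \ref{struct} this set contributes at most $Ce^{-b}$ to the upper limit. The set $\{\rho_{fg}\ge b\}$ is treated symmetrically. As $\ep$ and $b$ are arbitrary, \eqref{prop} follows.

The first limit in (c) now results from
\begin{gather*}
Xu-\theta_uXs=-(Xv-\theta_vXs)=\frac{\bar u\bar v}{\bar u+\bar v}(\alpha-\beta),\\
Xw-\theta_wXs=\bar w(\gamma-\alpha)+\frac{\bar w}{\bar u}(Xu-\theta_uXs).
\end{gather*}
The second follows from the first by \eqref{e2} and H\"older's inequality. Testing \eqref{ren} with $(1-\eta_k)\varphi$, $\varphi\in C_0^\infty(\Om)$, gives $\int\varphi\,\A(Xf)\cdot X\eta_k\to\int\varphi\,d\mu_\infty[f]$. Since $\A(Xs)\cdot X\eta_k\,dx=d\pi_k$, this and (c) prove (d) for such $\varphi$. The case $\varphi\equiv1$ follows from \eqref{pitight}.
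\end{proof}

\begin{lemma}\label{key}
For each $a>0$ there is $w\in\T$ such that $\bar u-e^{2a}\bar v\le w\le u$ a.e.\ and
\begin{equation}\label{noflux}
\lim_{k\to\infty}\int_{\{\rho\le a\}}\theta_w^{p-1}\,d\pi_k=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi_n=(1+T_nu-e^{2a}\bar v)_+$. This function is unchanged if $v$ is replaced by $T_nv$, and $0\le\psi_n\le T_nu$, so $\psi_n\in\So(\Om)$. It vanishes on $\{\rho\le2a\}$. Let $w_n$ be the $p$-superharmonic solution of the obstacle problem for $\psi_n$. By (P4), $w_n\le T_nu$ and $w_n\le w_{n+1}$. Hence $w=\lim w_n$ is $p$-superharmonic and satisfies the stated pointwise bounds.

If $f\le g$ belong to $\So(\Om)$ and $f$ is a weak supersolution, testing with $g-f$ gives $\|Xf\|_{L^p}\le\|Xg\|_{L^p}$. Applied to $T_kw_n\le T_ku$, this shows that $T_kw_n\to T_kw$ weakly in $\So(\Om)$, so $w\in\T$. Applied to $T_kw_n\le T_kw$, it shows, by uniform convexity, that
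\begin{equation}\label{strong}
XT_kw_n\to XT_kw\quad\text{in }L^p(\Om)\text{ for each }k.
\end{equation}

Fix a smooth nonincreasing $\Phi$ with $\Phi=1$ on $(-\infty,a]$ and $\Phi=0$ on $[2a,\infty)$, and let $h=-\Phi'$. The function $\varphi=\Phi(\rho)\eta_k\ge0$ vanishes where $\psi_n>0$. So $(w_n-t\varphi)_+$ is admissible in (P4) for $t>0$, which gives
$$\int_{\{w_n>t\varphi\}}\A(Xw_n)\cdot X\varphi\le0.$$
As $t\to0$ we obtain $\int\A(Xw_n)\cdot X\varphi\le0$. With $\gamma_n=X\log\bar w_n$ and $\Psi=\eta_kh(\rho)\bar w_n^{p-1}\ge0$, this reads
\begin{equation}\label{vi}
\int\Phi(\rho)\,\A(Xw_n)\cdot X\eta_k\le\int\Psi\,\A(\gamma_n)\cdot(\alpha-\beta).
\end{equation}

The right side is of first order in $\alpha-\beta$, while Lemma \ref{flux} controls only the second order quantity $D$. We pass from one to the other by the identity
\begin{equation}\label{three}
(\A(\alpha)-\A(\beta))\cdot\gamma-|\alpha|^p+|\beta|^p=D(\beta,\gamma)-D(\alpha,\gamma)-\A(\gamma)\cdot(\alpha-\beta),
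\end{equation}
which is checked by expanding $D$. The function $\Psi$ is bounded, lies in $\So(\Om)$, and
$$X\Psi=(p-1)\Psi\gamma_n+\bar w_n^{p-1}\big[\eta_kh'(\rho)(\alpha-\beta)+h(\rho)X\eta_k\big].$$
Insert it in \eqref{logeq} for $u$ and for $v$, subtract, and use \eqref{three} with $\gamma=\gamma_n$. All integrals converge, as $\alpha,\beta,\gamma_n\in L^p(\Om)$. The result is
$$(p-1)\int\Psi\,\A(\gamma_n)\cdot(\alpha-\beta)=J_1+J_2+J_3+J_4,$$
where
\begin{align*}
J_1&=(p-1)\int\Psi\,[D(\beta,\gamma_n)-D(\alpha,\gamma_n)],\\
J_2&=\int\bar w_n^{p-1}\eta_k\,h'(\rho)\,D(\alpha,\beta),\\
J_3&=\int\bar w_n^{p-1}h(\rho)\,(\A(\alpha)-\A(\beta))\cdot X\eta_k,\\
J_4&=\int\Psi\,\bar v^{1-p}\,d\mu_0[v]-\int\Psi\,\bar u^{1-p}\,d\mu_0[u].
\end{align*}
The integrands vanish off $E=\{a\le\rho\le2a\}$, and on $E$ we have $\bar w_n\le\bar u\le e^{2a}\bar v$. By \eqref{e3} and Lemma \ref{flux}(b),
$$J_1+J_2\le C\ep+C_\ep\int_E\eta_k\,\bar u^{p-1}D(\alpha,\beta).$$
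Moreover,
$$J_3\le C\int_E|\A(Xu)-e^{(p-1)\rho}\A(Xv)|\,|X\eta_k|,\qquad J_4\le C\int\eta_k\,d\mu_0[v].$$
The constants do not depend on $n$ or $k$, and these three integrals do not involve $n$. Each tends to $0$ as $k\to\infty$: the first by Lemma \ref{flux}(a), the second by Lemma \ref{flux}(c) and $\theta_u=e^\rho\theta_v$, and the third because $\mu_0[v]$ is finite and diffuse.

On $\{s<k\}$ we have $w_n\le w<k$, so by \eqref{strong} we may let $n\to\infty$ on the left of \eqref{vi}. Therefore
$$\limsup_{k\to\infty}\int\Phi(\rho)\,\A(Xw)\cdot X\eta_k\le C\ep$$
for every $\ep>0$. By Lemma \ref{flux}(c), $\int\Phi(\rho)\theta_w^{p-1}d\pi_k\to0$, which implies \eqref{noflux}.
\end{proof}

\begin{proposition}\label{two}
If $u,v$ are potential theoretic solutions and $\mu[u]\le\mu[v]$, then $u\le v$.
\end{proposition}

\begin{proof}
Write $\mu=\mu[v]$. The set $Z=\{s=\infty\}$ has capacity zero. By Lemma \ref{tight}, $\mu_\infty[u]$ and $\mu_\infty[v]$ are the restrictions of $\mu[u]$ and $\mu$ to $Z$. Hence
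$$\mu_0[u]\le\mu_0[v],\qquad\mu_\infty[u]\le\mu_\infty[v].$$
Fix $a>0$ and take $w$ from Lemma \ref{key}. We claim that $\mu_\infty[w]=0$.

Suppose not. Lemma \ref{flux}(d) gives $\mu_\infty[w]\le\mu_\infty[u]\le\mu_Z$. By the Radon--Nikodym theorem there are a compact set $F\subset Z$ and a constant $b$ with $\mu(F)>0$ and $\mu_F\le b\,\mu[w]$. Let $F\subset O'\Subset O\subset\Om$ with $O,O'$ open. The lower bound in Theorem \ref{wolff} gives $\W\mu_F\le c\,\bar w$ in $O'$. So by \eqref{split}, with a new $c$,
$$\bar v\le c\,\bar w+A'\,\W\mu_{O\setminus F}\quad\text{in }O'.$$
Thus, up to a null set, $O'$ is covered by $\{\rho>a\}$ and the two sets
$$S_1=\{\rho\le a,\ \bar v\le2c\,\bar w\},\qquad S_2=\{\rho\le a,\ v\le2A'\,\W\mu_{O\setminus F}\}.$$
By \eqref{noflux}, $\int_{S_1}\theta_v^{p-1}d\pi_k\to0$. On $S_2$ we have $\theta_v\ge(1+e^a)^{-1}$, so Lemmas \ref{flux}(c) and \ref{small} give
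$$\limsup_{k\to\infty}\int_{S_2}\theta_v^{p-1}d\pi_k\le(1+e^a)\F_v(S_2)\le C\mu(O\setminus F),$$
with $C$ independent of $O$. On $\{\rho>a\}$ we have $\theta_v\le e^{-a}\theta_u$. Choose $\varphi\in C_0^\infty(O')$ with $\chi_F\le\varphi\le1$, and apply Lemma \ref{flux}(d) to $v$ and to $u$:
$$\mu(F)\le\lim_{k\to\infty}\int\varphi\,\theta_v^{p-1}d\pi_k\le e^{-(p-1)a}\mu(O)+C\mu(O\setminus F).$$
Shrinking $O$ to $F$ contradicts $\mu(F)>0$. The claim is proved.

By Lemma \ref{flux}(d) with $\varphi\equiv1$, we now have $\int\theta_w^{p-1}d\pi_k\to0$. On $\{\rho>3a\}$ we have $w\ge(1-e^{-a})\bar u$, and so $\theta_w\ge(1-e^{-a})/2$. Hence $\pi_k(\{\rho>3a\})\to0$.

Apply \eqref{DS} to $(u,v)$ with $I=(3a,b)$, $b>3a$. Then $0\le H\le\widetilde H$, so the first term on the right is nonpositive. Both functions vanish on $\{\rho\le3a\}$, so the second term tends to $0$ by \eqref{holder}. It follows that $X\rho=0$ a.e.\ on $\{\rho>3a\}$. Since $(\rho-3a)_+\in\So(\Om)$, \eqref{sob} gives $\rho\le3a$ a.e. Let $a\to0$.
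\end{proof}

In particular, potential theoretic solutions are unique. Thus $\Pot\mu$ is well defined, satisfies \eqref{energy}, increases with $\mu$, and $\Pot(t\mu)=t^{1/(p-1)}\Pot\mu$.

\begin{proposition}\label{stab}
If $\mu_n\to\mu$ narrowly in $\Om$, then $\Pot\mu_n\to\Pot\mu$ in measure.
\end{proposition}

\begin{proof}
We follow the proof of \cite[Theorem 4.1]{PV3}. Let $B$ be as in Lemma \ref{small}, and put $u_n=\Pot_\Om\mu_n$, $z_n=\Pot_B\mu_n$. Then $u_n\le A_0\W\mu_n\le Cz_n$ in $\Om$. By \eqref{energy} and \eqref{sob}, the truncations of $u_n$ at a fixed level are precompact in $L^p$, and $|\{u_n>k\}|\le Ck^{1-p}$. The same holds for $z_n$. So every subsequence has a further subsequence along which $u_n\to u$ and $z_n\to z$ a.e., with finite limits.

By (P2) and \eqref{energy}, $u\in\T$, $\mu[u]=\mu$ in $\Om$, $\mu[z]=\mu$ in $B$, $u\le Cz$, and $\int_B|XT_kz|^p\le k\mu(\Om)$. For $x\in\Om$ and $k=\inf_{B_R(x)}z$, \eqref{sob} gives $k^pR^M\le CR^pk\mu(\Om)$, whence $k\le C\,\W\mu(x)$. Theorem \ref{wolff} now yields $u\le Cz\le C\,\W\mu$ in $\Om$. By uniqueness, $u=\Pot\mu$.
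\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{comp}}]
Only the inequality $\Pot\mu\le z$ remains. Let $\Om'\Subset\Om$ be open, and let $0\le\varphi\le1$ be continuous with compact support in $\Om'$. By Theorem \ref{wolff}, $\W(\varphi\mu[T_kz])$ is bounded in $\Om'$. So $f_k=\Pot_{\Om'}(\varphi\mu[T_kz])$ is bounded and belongs to $\So(\Om')$. Testing the equations for $f_k$ and $T_kz$ with $(f_k-T_kz)_+$, as (P3) allows, gives $f_k\le T_kz\le z$.

By (P2) and Proposition \ref{stab}, $\Pot_{\Om'}(\varphi\mu[z])\le z$. Now let $\varphi\to d\mu/d\mu[z]$ in $L^1(\Om',\mu[z])$. A second use of Proposition \ref{stab} gives $\Pot_{\Om'}\mu_{\Om'}\le z$ in $\Om'$.

Exhaust $\Om$ by open sets $\Om_n\Subset\Om_{n+1}$ and extend $u_n=\Pot_{\Om_n}\mu_{\Om_n}$ by zero. What we have just proved shows that $u_n\le u_{n+1}\le z$. By \eqref{energy} and (P2), $\lim u_n$ is a potential theoretic solution in $\Om$ with datum $\mu$. It therefore equals $\Pot\mu$.
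\end{proof}

\section{Lane--Emden type equations with data up to the boundary}\label{sec5}

We begin with three inequalities. The first is a form of Picone's inequality \cite{AH}.

\begin{lemma}\label{ineq}
Let $u,v$ be potential theoretic solutions, with $\rho,\alpha,\beta$ as in Sect. \ref{sec4}.
\begin{itemize}
\item[(a)] $\int|\varphi|^p(u+\ep)^{1-p}\,d\mu_0[u]\le\int|X\varphi|^p$ for $\varphi\in C_0^\infty(\Om)$ and $\ep>0$.
\item[(b)] $\mu_0[v](\{u>v\})\le\mu_0[u](\{u>v\})+\mu_\infty[u](\Om)$.
\item[(c)] If $\mu[u]=\mu[v]+f\,dx$ with $f\ge0$, then for $l\ge0$ and $\delta>0$,
$$\int_{\{l<\rho<l+\delta\}}\bar v^{p-1}D(\alpha,\beta)\le\delta\int_{\{\rho>l\}}f.$$
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply \eqref{logeq} to $u/\ep$ with $\Psi=|\varphi|^p$ and use Young's inequality.

For the rest use \eqref{DS} with $I=(l,l+\delta)$, so that $0\le H\le\min\{\delta,\widetilde H\}$. By Lemma \ref{flux}(c),
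\begin{multline*}
0\le\int_{\{\rho\in I\}}\bar u^{p-1}D(\alpha,\beta)\\
\le\int H\,d(\mu_0[u]-\mu_0[v])+\limsup_{k\to\infty}\int H(\theta_u^{p-1}-\theta_v^{p-1})\,d\pi_k.
\end{multline*}
By Lemma \ref{flux}(d) the last term is at most $\delta\mu_\infty[u](\Om)$. Taking $l=0$, dividing by $\delta$, and letting $\delta\to0$ gives (b). In case (c) we have $u\ge v$, so $\theta_u\ge\theta_v$. The last term is then at most $\delta(\mu_\infty[u]-\mu_\infty[v])(\Om)=0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}(i)--(iii)}]
(i) Let $\Lambda$ be the set of $\lambda\ge0$ for which an upper solution exists, and let $\lambda^*=\sup\Lambda$. If $z$ is an upper solution for $\lambda$ and $0<\tau<1$, then $\tau^{1/(p-1)}z$ is one for $\tau\lambda$. So $\Lambda$ is an interval containing $0$. Define
$$u_{\lambda,0}=0,\qquad u_{\lambda,j+1}=\Pot\big((T_ju_{\lambda,j})^q+\lambda\om\big).$$
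By Theorem \ref{comp} and induction, these functions increase with $j$ and with $\lambda$, and lie below every upper solution for $\lambda$. For $\lambda\in\Lambda$, (P2) and monotone convergence show that $u_\lambda=\lim_ju_{\lambda,j}$ satisfies $\mu[u_\lambda]=u_\lambda^q+\lambda\om$. It is the least upper solution.

Lemma \ref{ineq}(a) for $u_{\lambda,j+1}$ and Fatou's lemma give
\begin{equation}\label{hardyu}
\int u_\lambda^{q-p+1}|\varphi|^p\le\int|X\varphi|^p,\qquad\varphi\in C_0^\infty(\Om).
\end{equation}
Since $u_\lambda\ge u_{\lambda,1}=\lambda^{1/(p-1)}v$ and $v\not\equiv0$, it follows that $\lambda^*<\infty$. If $\lambda^*>0$, then \eqref{hardyu} also gives \eqref{hardy}, and shows that $\sup_{\lambda<\lambda^*}u_\lambda$ is finite a.e. By (P2) this supremum is an upper solution for $\lambda^*$. Hence $\Lambda=[0,\lambda^*]$.

(ii) Euclidean a priori estimates of this kind go back to \cite{BV}. Put $\tau=\lambda/\lambda^*$, $z=u_{\lambda^*}$, $z_n=u_{\lambda^*,n}$, and $d\sigma=z^qdx$. Fix $j$ and let $w=u_{\lambda,j+1}$. Let $f=(w/z)^{p-1}$ where $0<z<\infty$, and $f=0$ elsewhere. By the scaling used in (i), $f\le\tau$. For $t>0$, apply Lemma \ref{ineq}(b) to $w$ and $t^{1/(p-1)}z_{n+1}$:
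$$t\int_{E_n}(T_nz_n)^q\le\int_{E_n}(T_ju_{\lambda,j})^q+\lambda\om(\Om),\qquad E_n=\{w^{p-1}>tz_{n+1}^{p-1}\}.$$
The sets $E_n$ decrease and contain $\{f>t\}$, and their intersection lies in $\{f\ge t\}$ up to a null set. The integrand on the right is bounded and is at most $w^q=f^rz^q$. So $y(t)=\sigma(\{f>t\})$ is finite, and for a.e.\ $t\in(0,\tau)$,
$$ty(t)\le\int_{\{f>t\}}f^r\,d\sigma+\lambda\om(\Om)=t^ry(t)+J(t),$$
where $J(t)=\lambda\om(\Om)+r\int_t^\tau\xi^{r-1}y(\xi)\,d\xi$. Consequently,
$$-\frac{J'(t)}{J(t)}\le\frac{rt^{r-2}}{1-t^{r-1}},\qquad\text{and so}\qquad J(0)\le(1-\tau^{r-1})^{-r'}J(\tau).$$
Since $J(0)=\lambda\om(\Om)+\int w^q$, letting $j\to\infty$ proves \eqref{mass}. The data of $u_{\lambda,j}$ thus converge narrowly, and $u_\lambda=\Pot(u_\lambda^q+\lambda\om)$ by Proposition \ref{stab}.

(iii) Insert $u_\lambda^q\ge\lambda^rv^q$ in \eqref{mass}, subtract $\lambda\om(\Om)$, divide by $\lambda^r$, and let $\lambda\to0$. This gives \eqref{testing} for $E=\Om$. The general case follows because the threshold for $\om_E$ is at least $\lambda^*$. For the same reason, if $K\subset\Om$ is compact, (ii) provides a solution in $L^q(\Om)$ for the measure $\frac12\lambda^*\om_K$. Theorem \ref{PV} then gives (C).
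\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}(iv)}]
Put $\hat p=\max\{p,2\}$, $L=1+\log\bar v$, and now $d\sigma=\bar v^qdx$. We shall show that $\Pot(\om+\ep\sigma)\le C\bar v$ for small $\ep$, by a level set iteration in the manner of Stampacchia \cite{St}.

Let $K$ be as in (H$_N$), and choose open sets $K\subset O_1\Subset O_2\Subset O_3\Subset\Om$. By (H$_N$), \eqref{sob} and density,
\begin{equation}\label{HN}
\int\bar v^{q-p+1}L^N|\varphi|^p\le C\int|X\varphi|^p
\end{equation}
for all $\varphi\in\So(\Om)$ vanishing on $O_1$.

{\it Step 1: interior estimates.} Let $\om'=\om_{\overline{O}_3}$. By (C), both halves of Theorem \ref{PV} apply to a small multiple of $\om'$. So $\om'$ satisfies \eqref{ball} and \eqref{iter}. In $O_2$ we have
\begin{equation}\label{inner}
\bar v\le C(1+\W\om'),\qquad\W\om\le C\bar v,
\end{equation}
by \eqref{energy} and Theorem \ref{wolff}. In particular $\sigma(O_2)<\infty$.

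Take a smooth $\zeta$ with $\zeta=0$ on $O_1$ and $\zeta=1$ off $O_2$. Apply \eqref{HN} to
$$\varphi=\zeta\,(T_1v)\,(T_j\bar v)^{1/p'}(1+\log T_j\bar v)^{-\hat p/p}.$$
Summing \eqref{energy} over dyadic levels gives $\int|Xv|^p\bar v^{-1}L^{-\hat p}<\infty$. Also $\bar v^{p-1}\in L^1(O_2)$, so $\int|X\varphi|^p$ is bounded in $j$. Since $N\ge\hat p$, we conclude that $\sigma(\Om)<\infty$.

For $0<\ep\le1$ let $u=\Pot(\om+\ep\sigma)$, and define $\rho,\alpha,\beta$ as in Sect. \ref{sec4}. From here on, constants are independent of $\ep$. By \eqref{energy}, \eqref{inner} and \eqref{iter}, in $O_1$ we have
$$u\le C\big(1+\W\om+\W[(\W\om')^q]\big)\le C\bar v.$$
Thus $\rho\le l_1$ a.e.\ in $O_1$, for some $l_1\ge0$ independent of $\ep$.

{\it Step 2: a level set inequality.} Let $l\ge l_1$ and $0<\delta\le1$. Put
$$\psi=T_\delta\big((\rho-l)_+\big),\qquad y=\psi/L\in[0,1],\qquad\mathcal D=D(\alpha,\beta)\,\chi_{\{l<\rho<l+\delta\}}.$$
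By Lemma \ref{ineq}(c), $\int\bar v^{p-1}\mathcal D\le\ep\delta\,\sigma(\{\rho>l\})$. For $0<t<1$ we have, a.e.,
\begin{equation}\label{young}
y^{\hat p-1}|\beta|^{p-1}|X\psi|+y^{\hat p-p}|X\psi|^p\le2t\,y^{\hat p}|\beta|^p+C_t\mathcal D.
\end{equation}
This is clear where $|X\psi|\le ty|\beta|$. Elsewhere $y\le C_t|X\psi|/(|\beta|+|X\psi|)$. The left side is then at most $C_t|X\psi|^p$ if $p\ge2$, and at most $C_t(|\beta|+|X\psi|)^{p-2}|X\psi|^2$ if $p<2$. In both cases \eqref{equiv} gives \eqref{young}.

Test \eqref{ren} for $v$ with $\psi^{\hat p}(L^{1-\hat p}-j^{1-\hat p})_+\ge0$. Since $XL=\beta$,
$$(\hat p-1)\int_{\{L<j\}}\bar v^{p-1}y^{\hat p}|\beta|^p\le\hat p\int_{\{L<j\}}\bar v^{p-1}y^{\hat p-1}|\beta|^{p-1}|X\psi|.$$
Use \eqref{young} with small $t$, absorb, and let $j\to\infty$. One more use of \eqref{young} gives
$$\int\bar v^{p-1}\big(y^{\hat p}|\beta|^p+y^{\hat p-p}|X\psi|^p\big)\le C\ep\delta\,\sigma(\{\rho>l\}).$$
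Up to a constant, the left side dominates $\int|X\varphi_j|^p$, where $\varphi_j=(T_j\bar v)^{1/p'}y^{\hat p/p}$. These functions belong to $\So(\Om)$ and vanish on $O_1$. On $S=\{\rho>l+\delta\}$ we have
$$\varphi_j^p\uparrow\delta^{\hat p}\,\bar v^{p-1}L^{-\hat p}\ge c\,\delta^{\hat p}.$$
With $Y=\ep\delta^{1-\hat p}\sigma(\{\rho>l\})$, inequalities \eqref{HN} and \eqref{sob} therefore yield
$$\int_SL^{N-\hat p}\,d\sigma\le CY,\qquad|S|\le CY^\kappa.$$
Splitting $S$ according to whether $\log\bar v>t$, we obtain, for every $t>0$,
\begin{equation}\label{level}
\sigma(\{\rho>l+\delta\})\le Ct^{\hat p-N}Y+Ce^{qt}Y^\kappa.
\end{equation}

{\it Step 3: iteration.} Let $\delta_j=j^{-(N-\hat p)/(\hat p-1)}$ and $l_{j+1}=l_j+\delta_j$. Since $N>2\hat p-1$, the limit $l_\infty=\lim l_j$ is finite. Suppose that $\sigma(\{\rho>l_j\})\le e^{1-j}\sigma(\Om)$, which holds for $j=1$. For $l=l_j$ and $\delta=\delta_j$ we then have $Y\le C\ep j^{N-\hat p}e^{-j}$. Taking $t=(\kappa-1)j/(2q)$ in \eqref{level} gives
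$$\sigma(\{\rho>l_{j+1}\})\le C(\ep+\ep^\kappa)e^{-j},$$
with $C$ independent of $j$ and $\ep$. Fix $\ep$ so small that $C(\ep+\ep^\kappa)\le\sigma(\Om)$. The induction then closes, and $\rho\le l_\infty$ a.e.

Thus $u\le e^{l_\infty}\bar v$ and $\mu[u]\ge\ep e^{-ql_\infty}u^q+\om$. It follows that $\lambda^{1/(p-1)}u$ is an upper solution whenever $0<\lambda^{r-1}\le\ep e^{-ql_\infty}$. So $\lambda^*>0$, and the upper bound for $u_\lambda$ follows from minimality. The lower bound was noted in the proof of (i).
\end{proof}

\begin{remark}\label{ex1}
Theorem \ref{main}(iv) applies to measures which violate \eqref{cap}. Let $pr'<M$, let $B$ be the unit ball about the identity, and let $\Om=B\cap\{x_1>0\}$. Here $x_1$ is the first horizontal exponential coordinate, so that $Xx_1=(1,0,\dots,0)$. The bounded function $z=\sqrt{x_1}$ is $p$-superharmonic, and $\nu=\mu[z]=cx_1^{-(p+1)/2}dx$ has infinite mass near the identity. Since small balls have small capacity, there are compact sets $E_j\subset\Om$ with $\nu(E_j)\ge1$ and $C_{p,r'}(E_j)\le4^{-j}$. The finite measure
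$$\om=\sum_{j\ge1}2^{-j}\,\nu_{E_j}/\nu(E_j)$$
violates \eqref{cap}. But $\om\le\nu$, so $\om$ has locally bounded density, and $\Pot\om\le z$ by Theorem \ref{comp}. Hence (C) and (H$_N$) hold, and $\lambda^*>0$.
\end{remark}

\begin{remark}\label{ex2}
Conditions (C) and (H$_0$) together do not imply $\lambda^*>0$. Let $p<M$ and $q=M(p-1)/(M-p)$. For every finite $\om$, \eqref{energy} and \eqref{sob} give $|\{v>k\}|\le Ck^{-q}$, and hence $\int_Ev^{q-p+1}\le C|E|^{1-p/M}$. Applying \eqref{sob} to the dyadic truncations of $\varphi$, we get
$$\int v^{q-p+1}|\varphi|^p\le C\sum_{i\in\mathbb Z}2^{ip}|\{|\varphi|>2^i\}|^{1-p/M}\le C\int|X\varphi|^p.$$
So (H$_0$) always holds. Now take disjoint balls $B_{10d_j}(x_j)\subset\Om$, only finitely many of which meet any compact subset of $\Om$. Let $E_j=B_{\ep_j}(x_j)$ with $\ep_j<d_j$, and $\om=\sum_j2^{-j}|E_j|^{-1}\chi_{E_j}\,dx$. The density is locally bounded, so (C) holds. By Theorem \ref{wolff},
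$$\Pot\om_{E_j}(x)^{p-1}\ge c\,2^{-j}d(x,x_j)^{p-M}\quad\text{if }\ep_j<d(x,x_j)<d_j.$$
Thus $\int(\Pot\om_{E_j})^q\ge c\,2^{-jr}\log(d_j/\ep_j)$. If $\ep_j\to0$ fast enough, \eqref{testing} cannot hold, and $\lambda^*=0$.
\end{remark}

\section{Global minimal solutions}\label{sec6}

The results on $\G$ follow by exhaustion with concentric balls $B_n$ of radius $n$.

\begin{proof}[{\bf Proof of Theorem \ref{global}}]
(i) Let $u_n=\Pot_{B_n}\om_{B_n}$. By Theorem \ref{comp} and \eqref{energy}, $u_n\le u_{n+1}\le A_0\W^\infty\om$ in $B_n$. By (P2), $u=\lim u_n$ is $p$-superharmonic on $\G$ and $\mu[u]=\om$. If $z\ge0$ is $p$-superharmonic and $\mu[z]\ge\om$, then Theorem \ref{comp} gives $u_n\le z$, so $u\le z$. The choice $z=u-\inf_\G u$ shows that $\inf_\G u=0$.

(ii) Let $z$ be any solution of the inequality. It is an upper solution in $B_n$ for $\om_{B_n}$ and $\lambda=1$. Let $u_n$ be the least one, given by Theorem \ref{main}(i), with $u_n=0$ if $\om_{B_n}=0$. By minimality, $u_n\le u_{n+1}\le z$ in $B_n$. The limit $u$ does not depend on $z$, lies below $z$, and satisfies $\mu[u]=u^q+\om$ by (P2). Inequality \eqref{hardyu} passes to the limit for all $\varphi\in C_0^\infty(\G)$. Dilating a fixed $\varphi\ne0$ gives $(\inf_\G u)^{q-p+1}\le Ct^{-p}$ for all $t>0$. Hence $\inf_\G u=0$.
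\end{proof}

\end{document}
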